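# Densities for degenerate α-stable processes killed at a boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a boundary theory for the fractional kinetic Fokker–Planck operator
$$\Delta_v^{\alpha/2}+v\cdot\nabla_x+b(x,v)\cdot\nabla_v$$
in a smooth bounded domain with an absorbing wall. For every $\alpha\in(0,2)$ we prove two-sided bounds on the Dirichlet heat kernel at bounded velocities. For $\alpha>1$, solutions are Hölder continuous up to the wall with the optimal kinetic exponent $\alpha/(\alpha+2)$, and they have a first-order expansion at grazing points. For $\alpha=1$, the boundary exponent is an explicit function of the curvature, the velocity and the force. For $\alpha<1$ and $b=0$, solutions are continuous up to the wall if and only if the domain is convex.

## 1. Introduction and main results

We start from the kinetic stochastic differential equation for $Z_t=(X_t,V_t)\in\mathbb R^{2d}$,
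$$dX_t=V_t\,dt,\qquad dV_t=b(X_t,V_t)\,dt+dL_t,\qquad Z_0=z=(x,v).\tag{1.1}$$
Here $L$ is the Lévy process with $\mathbb Ee^{i\xi\cdot L_t}=e^{-t|\xi|^\alpha}$, $\alpha\in(0,2)$, and $b$ is smooth and bounded together with all its derivatives. The generator is $\mathscr L=\Delta_v^{\alpha/2}+v\cdot\nabla_x+b\cdot\nabla_v$, and we write $P_t$ for the semigroup.

Zhang [18, Theorem 1.3] proved that, for every $\alpha$ and $t>0$, $Z_t$ has a density
$$p_t(z,z')\in C_b^\infty(\mathbb R^{2d}\times\mathbb R^{2d}).\tag{1.2}$$
Much more is now known away from boundaries. Hao, Peng and Zhang [5] proved a nonlocal Hörmander theorem. Hou and Zhang [6] obtained two-sided heat kernel bounds for $b=0$. Rough kernels are treated in [8, 1], motivated by the non-cutoff Boltzmann equation.

Boundary theories exist for the two operators from which $\mathscr L$ is built. For the fractional Laplacian, Chen, Kim and Song [4] and Bogdan, Grzywny and Ryznar [3] estimated the Dirichlet heat kernel, and Ros-Oton and Serra [15] found the boundary behaviour of solutions. For $\alpha=2$, the theory goes back to McKean [12] and includes [7, 11, 17, 16].

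For nonlocal kinetic equations, the closest work we know is that of Profeta and Simon [14]. They computed the persistence exponent of the integral of a one-dimensional stable process, which corresponds to a half-line without force; see also [9]. Ouyang and Silvestre [13] proved $L^\infty$ bounds for the non-cutoff Boltzmann equation in domains. We know of no earlier determination of the optimal boundary regularity, or of the Dirichlet heat kernel, for $\mathscr L$ in a curved domain.

Let $\Omega\subset\mathbb R^d$ be a smooth, bounded, connected open set. Put $D=\Omega\times\mathbb R^d$, $D_R=D\cap\{|v|\le R\}$, and
$$\tau=\inf\{t>0:X_t\notin\Omega\},\qquad P^\Omega_tf(z)=\mathbb E_z[f(Z_t);\tau>t].$$
For bounded measurable $f$ and $F$, the function
$$\phi(t,z)=P_t^\Omega f(z)+\mathbb E_z\int_0^{t\wedge\tau}F(t-s,Z_s)\,ds\tag{1.3}$$
is the probabilistic solution of $\partial_t\phi=\mathscr L\phi+F$, $\phi(0)=f$, with absorption at the wall.

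Let us first examine the motion normal to the wall. Fix $\rho\in C_b^\infty(\mathbb R^d)$ with $\Omega=\{\rho>0\}$ and $|\nabla\rho|\le1$, equal to the signed distance near $\partial\Omega$. For $z=(x,v)$ set
$$y=\rho(x),\qquad u=v\cdot\nabla\rho(x),\qquad a(z)=\nabla^2\rho(x)[v,v]+b(z)\cdot\nabla\rho(x).$$
While $X$ is near the wall, the values $(Y_t,U_t)$ of $(y,u)$ along the process satisfy
$$dY_t=U_t\,dt,\qquad dU_t=a(Z_t)\,dt+d\Lambda_t,\qquad d\Lambda_t=\nabla\rho(X_t)\cdot dL_t.\tag{1.4}$$
By rotational invariance, $\Lambda$ is a one-dimensional symmetric $\alpha$-stable process.

A point with $y=u=0$ is called *grazing*. From such a point, the noise changes $U$ by about $t^{1/\alpha}$ in time $t$, while curvature and force change it by about $at$. This suggests a transition at $\alpha=1$, which cannot be seen in (1.2).

To state the results, put
$$\gamma=\frac{\alpha}{\alpha+2},\qquad r=|u|+y^{\frac1{1+\alpha}},\qquad \mathfrak h_\mu(y,u)=\big(y+u_+^{1+\alpha}\big)\,r^{\mu-1-\alpha},$$
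$$\mathbf d(z,z')=|x-x'|^{\frac1{1+\alpha}}+|v-v'|.$$
A hat refers to the dual system $d\hat X=-\hat V\,dt$, $d\hat V=-b\,dt+dL$. After the change $v\mapsto-v$, this is again of the form (1.1). Let
$$H(z)=\mathbb P_z(\tau>1),\qquad \hat H(z)=\mathbb P_z(\hat\tau>1).$$
We write $A\asymp B$ if $A/B$ lies between two positive constants. Unless stated otherwise, constants may depend on $\alpha,d,\Omega,b,t$ and $R$.

**Theorem 1.1.** *Let $\alpha\in(0,2)$ and $t,R>0$. The kernel $P_t^\Omega$ has a density $p^\Omega_t$, and for all $z\in D_R$ and almost all $z'\in D_R$,*
$$p_t^\Omega(z,z')\asymp H(z)\,\hat H(z').\tag{1.5}$$
*If $\alpha>1$, then on $D_R$,*
$$H(z)\asymp\mathfrak h_\gamma(y,u),\qquad \hat H(z)\asymp\mathfrak h_\gamma(y,-u).\tag{1.6}$$

**Theorem 1.2.** *Assume either that $\alpha>1$, or that $b=0$ and $\Omega$ is convex. Then for $t>0$ and $z,z'\in D_R$,*
$$|\phi(t,z)-\phi(t,z')|\le C(\|f\|_\infty+\|F\|_\infty)\,\mathbf d(z,z')^{\alpha/(\alpha+2)}.$$
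*For $\alpha>1$, the exponent cannot be raised near any grazing point. For $\alpha\le1$, it cannot be raised in the class of convex domains.*

**Theorem 1.3.** *Let $\alpha>1$, and let $h\asymp\mathfrak h_\gamma$ be the explicit function of Lemma 2.2. There is $\varepsilon>0$ such that, for every $t>0$ and every grazing point $z_0$ with $|v_0|\le R$, some number $c(t,z_0)$ satisfies*
$$\Big|\frac{\phi(t,z)}{h(y,u)}-c(t,z_0)\Big|\le C(\|f\|_\infty+\|F\|_\infty)\,\mathbf d(z,z_0)^\varepsilon,\qquad z\in D_{R+1}.$$

For $\alpha\le1$, the factors in (1.5) depend on the geometry. The following statements also hold for $\hat H$, with $u$ replaced by $-u$.

**Theorem 1.4.** *Let $z_0$ be a grazing point and $a_0=a(z_0)$.*

*(i) Let $\alpha=1$ and*
$$\gamma_0=\frac{\pi-2\arctan a_0}{3\pi+2\arctan a_0}\in(0,1).$$
*For each $\varepsilon>0$, we have $C^{-1}\mathfrak h_{\gamma_0+\varepsilon}\le H\le C\,\mathfrak h_{\gamma_0-\varepsilon}$ near $z_0$.*

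*(ii) If $\alpha<1$ and $a_0<0$, then $H\asymp u+\sqrt{u^2+y}$ near $z_0$.*

*(iii) If $\alpha<1$ and $a_0>0$, then $H$ is bounded below on $\{u\ge0\}$ near $z_0$, while $\liminf_{z\to z_0}H(z)=0$.*

*For $\alpha\ge1$, $P_t^\Omega f$ extends continuously to $\overline D$ for all bounded measurable $f$ and all $t>0$. For $\alpha<1$ and $b=0$, this holds if and only if $\Omega$ is convex.*

**Remark 1.5.** The exponents in Theorem 1.2 are $\alpha/(\alpha+2)$ in $v$ and $\alpha/((\alpha+1)(\alpha+2))$ in $x$. At $\alpha=2$ they become the values $1/2$ and $1/6$ that appear in [7]. Kim [10] showed that non-convex walls create discontinuities for the Boltzmann equation with angular cutoff, which has no smoothing in $v$. By Theorem 1.4(iii), they also do so for an operator whose whole-space heat kernel is smooth.

**Remark 1.6.** We do not track the constants as $t\to0$ or $R\to\infty$. For $\alpha=1$, we identify the exponent only up to an arbitrarily small loss. For $\alpha<1$, we do not classify the grazing points with $a_0=0$.

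The argument rests on a positive harmonic function $h$ for the half-line problem. Its construction adapts the idea of Profeta and Simon [14] of integrating a negative power of the position over time. The degree of $h$ is $\alpha$ times their persistence exponent. Because the operator is nonlocal, a convex function of $h$ is a strict subsolution right up to the wall, and this absorbs both curvature and force. The form of (1.5) is modelled on [3, 4], and the iteration in Theorem 1.3 on [15].

Sections 2 to 5 prove the four theorems in order.

## 2. Proof of Theorem 1.1

### 2.1. A harmonic function on the half-plane

Let $V_t=v+\int_0^t\mathsf b_s\,ds+L_t$, where $\mathsf b$ is any bounded adapted process. For $0<\eta\le1/4$ put
$$\sigma_\eta=\eta\wedge\inf\{t:|V_t-v|\ge\eta\}.$$

**Lemma 2.1.** *For $0\le q<\alpha$ and every stopping time $\zeta\le\sigma_\eta$,*
$$\mathbb E\big[(1+|V_\zeta-v|)^q;\ \zeta=\sigma_\eta\big]\le C\,\mathbb E\zeta,$$
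*where $C$ depends only on $\alpha,d,q,\eta$ and the bound on $\mathsf b$.*

*Proof.* Take a smooth $\chi\ge0$ with $\chi(0)=0$ and $\chi(w)=(1+|w|)^q$ for $|w|\ge\eta$. Both $\nabla\chi$ and $\Delta^{\alpha/2}\chi$ are bounded on $\{|w|\le\eta\}$. Dynkin's formula gives $\mathbb E\chi(V_\zeta-v)\le C\,\mathbb E\zeta$. In addition, $\mathbb P(\zeta=\eta)\le\mathbb E\zeta/\eta$. ∎

On $(0,\infty)\times\mathbb R$ consider
$$\mathscr A=u\,\partial_y+a_0\,\partial_u+\Delta_u^{\alpha/2},$$
where $a_0$ is a constant and $a_0=0$ unless $\alpha=1$. Put
$$\varpi=1+\frac2\pi\arctan a_0,\qquad \gamma_*=\frac{1+\alpha-\varpi}{1+\alpha+\varpi}.$$
Thus $\gamma_*=\gamma$ if $a_0=0$, and $\gamma_*=\gamma_0$ if $\alpha=1$. In all cases $0<\gamma_*<1\wedge\alpha$.

**Lemma 2.2.** *There is a continuous function $h$ on $[0,\infty)\times\mathbb R$, smooth for $y>0$, such that*
$$\mathscr Ah=0\ \ (y>0),\qquad h(\lambda^{1+\alpha}y,\lambda u)=\lambda^{\gamma_*}h(y,u),\qquad |\partial_uh|\le Cr^{\gamma_*-1},\qquad h\asymp\mathfrak h_{\gamma_*}.$$

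*Proof. Step 1: a family of homogeneous solutions.* For $0<\mu\le\gamma_*$ put
$$s=\frac{\alpha-\mu}{1+\alpha},\qquad\beta=1+\frac1\alpha,\qquad\kappa=1-ia_0,$$
so that $s\beta=1-\mu/\alpha$. For $t>0$ and $x\in\mathbb R$ define
$$G(t,x)=\operatorname{Re}\Big[e^{i\pi(1-s)/2}\int_0^\infty\xi^{s-1}\exp\Big(i\xi x-\frac{\kappa\,\xi^\alpha t^{1+\alpha}}{1+\alpha}\Big)d\xi\Big].$$
Rotate the ray of integration through a small angle with the sign of $x$. This gives, uniformly in $\mu$,
$$|\partial_x^kG(t,x)|\le C_k(t^\beta+|x|)^{-s-k}.\tag{2.1}$$
It also shows that $G$ extends continuously to $t=0$, $x>0$, with value $\Gamma(s)x^{-s}\operatorname{Re}e^{i\pi/2}=0$. Set
$$h_\mu(y,u)=\int_0^\infty\big[G(t,0)-G(t,y+ut)\big]\,dt,\qquad h=h_{\gamma_*}.\tag{2.2}$$

By (2.1), the integrand is $O(t^{-1+\mu/\alpha})$ at zero and $O(t^{-1-(1-\mu)/\alpha})$ at infinity. Hence $h_\mu(y,u)$ is jointly continuous in $(\mu,y,u)$. By scaling it is homogeneous of degree $\mu$, and the integral of the absolute value in (2.2) is at most $Cr^\mu$. For $y>0$, (2.1) also allows differentiation under the integral to any order.

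The function $k_t(y,u)=G(t,y+ut)$ satisfies $\partial_tk_t=\mathscr Ak_t$, as one sees on the exponentials. Since $\mu<\alpha$, the bounds just noted justify Fubini's theorem, and
$$\mathscr Ah_\mu=-\int_0^\infty\partial_tk_t\,dt=G(0,y)=0,\qquad y>0.$$

*Step 2: boundary values.* For $y=0$, replace $\xi$ by $\xi/t$ and integrate in $t$ first. We obtain
$$h_\mu(0,u)=\Gamma(1-s)\operatorname{Re}\Big[e^{i\pi(1-s)/2}\Big(\frac{\kappa}{1+\alpha}\Big)^{s-1}\int_0^\infty\frac{1-e^{i\xi u}}{\xi^{1+\mu}}\,d\xi\Big].$$
The last integral equals $\mu^{-1}\Gamma(1-\mu)(-iu)^\mu$. Therefore, with $c_\mu>0$,
$$h_\mu(0,u)=c_\mu|u|^\mu\cos\Big[\frac\pi2\Big(\varpi\,\frac{1+\mu}{1+\alpha}-\mu\operatorname{sgn}u\Big)\Big].$$
The cosine is positive, except when $u<0$ and $\mu=\gamma_*$, where it vanishes. In particular $h(0,u)=c\,u_+^{\gamma_*}$ with $c>0$.

*Step 3: positivity.* Suppose that $h_\mu\ge0$ and that $h_\mu(y,u)=0$ at a point with $y>0$. The gradient vanishes there, so the equation forces $h_\mu(y,\cdot)\equiv0$. This is impossible, because $u^{-\mu}h_\mu(y,u)\to h_\mu(0,1)>0$ as $u\to+\infty$. Thus $h_\mu\ge0$ implies $h_\mu>0$ for $y>0$.

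Next, $G(t,0)=c'_\mu t^{-1+\mu/\alpha}$, where $c'_\mu$ is a positive multiple of
$$\cos\Big(\frac{\pi(1-s)}2+\frac s\alpha\arctan a_0\Big).$$
It has a positive limit as $\mu\downarrow0$. On the compact arc $\{r=1\}$, the following quantities are bounded uniformly in $\mu$:
$$\int_0^1|k_t|\,dt\le C\int_0^1|y+ut|^{-s}dt,\qquad\int_1^\infty|G(t,0)-k_t|\,dt.$$
Hence $h_\mu=\alpha c'_\mu/\mu+O(1)$ is positive on the arc for small $\mu$.

As $\mu$ increases, a first zero on the arc cannot occur for $\mu<\gamma_*$. The endpoints are excluded by Step 2, and interior points by the first paragraph of this step. So $h\ge0$, and consequently $h>0$ for $y>0$.

*Step 4: the derivative.* Let $\mu=\gamma_*$ and $r=1$. By (2.1),
$$|\partial_uh|\le C\int_0^\infty t\,(t^\beta+|y+ut|)^{-1-s}dt.$$
The part $t\ge1$ is bounded. Where $t\le1$ and $|y+ut|\ge ct$, the integrand is at most $Ct^{-s}$. For small $c$, on the remaining set we have $|u|\asymp1$ and $t\asymp y$. That set contributes at most
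$$Cy\int_{\mathbb R}(y^\beta+|x|)^{-1-s}dx\le Cy^{1-s\beta}\le C.$$
Homogeneity gives the stated bound.

*Step 5: comparison with $\mathfrak h_{\gamma_*}$.* By homogeneity and positivity, it remains to prove that $h\asymp y$ for $-1\le u\le-1/2$ and $0<y\le1/16$. Let $(Y,U)$ be the process with generator $\mathscr A$, and let $\tau_Y$ be the first zero of $Y$. Define $\sigma_{1/4}$ using $U$, and put $\zeta=\tau_Y\wedge\sigma_{1/4}$. Before $\zeta$, $Y$ decreases with speed between $1/4$ and $5/4$. Hence $\mathbb E\zeta\asymp y$.

Apply Dynkin's formula until $Y$ reaches a small positive level, and let that level tend to zero. Dominated convergence applies because $h\le Cr^{\gamma_*}$ and $\gamma_*<\alpha$. On $\{\zeta=\tau_Y\}$ we have $U_{\zeta-}\le0$, so the boundary term vanishes. Thus
$$h(y,u)=\mathbb E[h(Y_\zeta,U_\zeta);\ \zeta<\tau_Y].$$
By Lemma 2.1 this is at most $C\,\mathbb E\zeta$. It is at least $c\,\mathbb E\zeta$, because before $\zeta$ the process $U$ jumps into $[1,2]$ at a rate bounded below, and $h\ge c$ on $[0,1]\times[1,2]$. ∎

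Dynkin's formula for functions of $h$ will always be justified as in Step 5.

Fix $\epsilon\in(0,1)$ with $\gamma_*(1+\epsilon)<\alpha$. If $\alpha>1$, require also that $\epsilon\gamma_*<\alpha-1$. Define
$$\varphi(x)=\int_0^x\frac{\xi^\epsilon}{1+\xi^\epsilon}\,d\xi,\qquad \Psi_\pm=h\pm\varphi(h).$$
Then $0\le\Psi_-\le h\le\Psi_+\le2h$.

**Lemma 2.3.** *Let $A\ge0$, with $A=0$ if $\alpha\le1$. There are $r_0\in(0,1)$ and $C$ such that, for $y>0$ and $|e|\le A$,*
$$\pm(\mathscr A+e\,\partial_u)\Psi_\pm\ge\begin{cases}1,&r\le r_0,\\-C,&r>r_0.\end{cases}$$
*If $\alpha>1$, the bound $1$ may be replaced by $r^{\gamma-1}$.*

*Proof.* Write $h'=h(y,u')$. Since $\mathscr Ah=0$,
$$\mathscr A\varphi(h)=c_\alpha\int_{\mathbb R}\frac{\varphi(h')-\varphi(h)-\varphi'(h)(h'-h)}{|u'-u|^{1+\alpha}}\,du'.$$
The integrand is nonnegative by convexity. By Lemma 2.2, there is a constant $K\ge2$ such that $h'\ge2h$ and $h'\asymp r^{\gamma_*}$ for $u'\in[Kr,2Kr]$. For small $r$, the numerator is at least $c\,r^{\gamma_*(1+\epsilon)}$ on this interval. Hence
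$$\mathscr A\varphi(h)\ge c\,r^{\gamma_*(1+\epsilon)-\alpha}\quad\text{for small }r.$$
On the other hand, $|e\,\partial_u\Psi_\pm|\le CAr^{\gamma_*-1}$. The choice of $\epsilon$ now gives the claim. ∎

### 2.2. Survival probabilities

Let $V$ and $\sigma_\eta$ be as in Lemma 2.1. Let $\Lambda=\int n_s\cdot dL_s$, where $n$ is predictable and $|n|=1$. Consider
$$dY_t=U_t\,dt,\qquad dU_t=(a_0+e_t)\,dt+d\Lambda_t,\qquad(Y_0,U_0)=(y,u),$$
with $e$ adapted, $|e_t|\le A$, and $A$ as in Lemma 2.3. Let $\tau_Y$ be the first zero of $Y$.

**Lemma 2.4.** *Suppose that $y>0$, $r(y,u)\le R$, and $|U_t-u|\le K(|V_t-v|+t)$ for $t\le\sigma_\eta$. For every sufficiently small $\eta$,*
$$\mathbb E(\tau_Y\wedge\sigma_\eta)\asymp h(y,u).\tag{2.3}$$
*If $\alpha>1$, then for every stopping time $\zeta\le\tau_Y\wedge1$,*
$$\mathbb E\int_0^\zeta r(Y_t,U_t)^{\gamma-1}dt\le h(y,u)+C\,\mathbb E\zeta.\tag{2.4}$$
*The threshold for $\eta$ and the constants depend only on $\alpha,d,a_0,A,K,R$ and the bound on $\mathsf b$. The constants in (2.3) also depend on $\eta$.*

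*Proof.* Estimate (2.4) follows from Dynkin's formula for $\Psi_-\ge0$ and Lemma 2.3.

For (2.3), let $\zeta=\tau_Y\wedge\sigma_\eta$. Lemmas 2.3 and 2.1 give
$$h(y,u)\le\Psi_+(y,u)\le\mathbb E[\Psi_+(Y_\zeta,U_\zeta);\ \zeta<\tau_Y]+C\,\mathbb E\zeta\le C\,\mathbb E\zeta.$$
For the reverse bound, take $\eta$ small and distinguish three cases.

- If $r\le r_0/2$, then $r(Y_t,U_t)\le r_0$ before $\zeta$. So $\mathbb E\zeta\le\Psi_-(y,u)\le h(y,u)$.
- If $r>r_0/2$ and $u\le-r_0/4$, then $U_t\le-r_0/8$ before $\zeta$. So $\zeta\le8y/r_0\le Ch(y,u)$.
- Otherwise $h(y,u)\ge c$, while $\zeta\le1$. ∎

We return to (1.1) and put $m_\eta(z)=\mathbb E_z(\tau\wedge\sigma_\eta)$.

We use the following support property. The process $L$ stays in any uniform neighbourhood of a given continuous path from $0$ with positive probability. Indeed, the jumps below a small threshold contribute little, and the independent larger jumps can follow a step approximation of the path. By a covering argument, the lower bound is uniform over compact families of paths.

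**Lemma 2.5.** *Let $t>\eta$, and let $O\subset D$ be open and nonempty. On $D_R$, with constants depending also on $\eta$ and $O$,*
$$P_t^\Omega1_O\asymp\mathbb P_\cdot(\tau>t)\asymp\mathbb E_\cdot(\tau\wedge t)\asymp m_\eta\asymp H.$$

*Proof.* Lemma 2.1 gives $\mathbb P_z(\sigma_\eta<\tau)\le Cm_\eta(z)$. This bounds the first three quantities by $Cm_\eta$. It remains to show that $P^\Omega_t1_O\ge c\,m_\eta$.

Let $\mathscr K=\{(x,w):x\in\overline\Omega,\ |w-\nabla\rho(x)|\le1/2\}$. Before $\tau\wedge\sigma_\eta$, the velocity jumps into $B(\nabla\rho(X_s),1/2)\setminus B(v,\eta)$ at a rate bounded below. Such a jump can only take place at time $\sigma_\eta$. By the compensation formula,
$$\mathbb P_z(\sigma_\eta<\tau,\ Z_{\sigma_\eta}\in\mathscr K)\ge c\,m_\eta(z).\tag{2.5}$$

At a point of $\mathscr K$ over $\partial\Omega$, the velocity points strictly inward. Since $\Omega$ is connected, for each $z_1\in\mathscr K$ and $s\in[t-\eta,t]$ there is a smooth curve with initial position and velocity $z_1$ that stays in $\Omega$ on $(0,s]$ and ends with position and velocity in $O$. This curve solves (1.1) with $L$ replaced by a smooth path.

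The support property and Gronwall's inequality give $\mathbb P_{z_1}(\tau>s,Z_s\in O)>0$, locally uniformly in $(z_1,s)$ and hence uniformly. Combine this with (2.5) and the strong Markov property. The comparison with $H$ is the case $t=1$. ∎

### 2.3. The density

*Proof of Theorem 1.1.* Let $\alpha>1$. For $x$ near the wall and small $\eta$, (1.4) holds up to $\sigma_\eta$, with $a(Z_t)$ bounded and $|U_t-u|\le|V_t-v|+Ct$. Lemmas 2.4 and 2.5 give $H\asymp\mathfrak h_\gamma$. Away from the wall, both sides are comparable to $1$. Applying this to the dual system completes the proof of (1.6).

Now let $\alpha\in(0,2)$. Since $P_t^\Omega\le P_t$, a density exists and is bounded by $\|p_t\|_\infty$. We need two further facts.

*Duality.* For a fixed path of $L$, the map $z\mapsto Z_t(z)$ is a diffeomorphism with Jacobian $\exp\int_0^t\operatorname{div}_vb(Z_s)\,ds\asymp1$. The reversed trajectory solves the dual equation driven by the reversed increments of $L$, which have the law of $L$. The event that the position stays in $\Omega$ on $[0,t]$ is unchanged by reversal. So, for $f,g\ge0$,
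$$\int_Df\,P_t^\Omega g\asymp\int_Dg\,\hat P_t^\Omega f.\tag{2.6}$$
In other words, the killed semigroup carries a density $f$ to a density comparable to $\hat P_t^\Omega f$.

*Continuity.* For $|f|\le1$ and $0<\epsilon<t$,
$$\big|P_t^\Omega f(z)-P_\epsilon(1_DP^\Omega_{t-\epsilon}f)(z)\big|\le\mathbb P_z(\tau\le\epsilon).\tag{2.7}$$
The right side tends to zero locally uniformly in $D$. By (1.2) and Scheffé's lemma, $z\mapsto P_t^\Omega(z,\cdot)$ is therefore continuous in total variation on $D$. The same is true for the dual.

Let $f_z$ be the density of $P^\Omega_{2s}(z,\cdot)$. Then
$$\|f_z\|_\infty\le\|p_s\|_\infty\,\mathbb P_z(\tau>s),$$
and $z\mapsto f_z$ is continuous into $L^\infty$. By (2.6),
$$p^\Omega_{3s}(z,z')\asymp q(z,z'):=\hat P_s^\Omega f_z(z')\quad\text{for almost all }z'.$$
With $s=t/3$, Lemma 2.5 gives the upper bound in (1.5).

For the lower bound, take $s=t/9$. The function $q$ is jointly continuous on $D\times D$ and is not identically zero. So there are nonempty open sets $O_1,O_2$ such that $p_{t/3}^\Omega(z,\cdot)\ge c$ almost everywhere on $O_2$, for all $z\in O_1$. The semigroup property and (2.6) yield
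$$p_t^\Omega(z,z')\ge c\,P^\Omega_{t/3}1_{O_1}(z)\;\hat P^\Omega_{t/3}1_{O_2}(z')$$
for almost all $z'$. Lemma 2.5 completes the proof. ∎

## 3. Proof of Theorem 1.2

We first give an estimate in the whole space.

**Lemma 3.1.** *If $b=0$ or $\alpha>1$, then for $0<T\le1$,*
$$|P_Tf(z)-P_Tf(z')|\le CT^{-1/\alpha}\,\mathbf d(z,z')\,\|f\|_\infty.$$

*Proof.* Let $P^0$ be the semigroup for $b=0$, and let $I=\int_0^1L_s\,ds$. By scaling,
$$P^0_Tf(z)=\mathbb Ef(x+Tv+T^{1+1/\alpha}I,\ v+T^{1/\alpha}L_1).$$
The contribution to $(I,L_1)$ of the jumps smaller than $1$ has all moments and a rapidly decreasing characteristic function. It is independent of the rest, so $(I,L_1)$ has a density with integrable gradient. Thus
$$|P^0_Tf(z)-P^0_Tf(z')|\le C\|f\|_\infty\min\big(1,\ T^{-1-1/\alpha}|x-x'|+T^{-1/\alpha}|v-v'|\big).$$
This proves the lemma for $b=0$.

For $\alpha>1$ and $f\in C_b^2$, use Duhamel's formula
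$$P_Tf=P_T^0f+\int_0^TP^0_{T-s}(b\cdot\nabla_vP_sf)\,ds.$$
Since $1/\alpha<1$, the singular Gronwall inequality gives $\|\nabla_vP_sf\|_\infty\le Cs^{-1/\alpha}\|f\|_\infty$. Inserting this into the same formula proves the claim for such $f$, and hence for all bounded $f$. ∎

Next we define a distance to absorption. For $y>0$, let $\delta(y,u)>u_+$ be the root of $\delta^\alpha(\delta-u)=y$. For $s>0$,
$$s\ge\delta(y,u)\iff y+s^\alpha(u-s)\le0.\tag{3.1}$$
If $u\ge0$, then $r\le2\delta$. If $u<0$, then $\delta\le r$ and $y\le\delta^\alpha r$. In both cases
$$\mathfrak h_\gamma(y,u)\le C\,\delta(y,u)^\gamma.\tag{3.2}$$

If $\alpha>1$, let $\mathscr R=\{\rho\}$. If $\alpha\le1$, so that $b=0$ and $\Omega$ is convex, let $\mathscr R$ consist of the affine functions $x\mapsto(x-x_1)\cdot\nabla\rho(x_1)$, $x_1\in\partial\Omega$. In either case, $\Omega$ is the set where all members of $\mathscr R$ are positive. Each member defines coordinates $(y,u)$ as before, and we put
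$$\delta(z)=1\wedge\min_{\mathscr R}\delta(y,u),\qquad L_T^*=\sup_{t\le T}|L_t|.$$

**Lemma 3.2.** *There is $K\ge1$ such that the following hold for $z,z'\in D_R$, $0<s\le1$ and $T\le s^\alpha$.*

*(i) If $Ks<\delta(z)$, then $\tau>T$ on $\{L_T^*\le s\}$.*

*(ii) If $s\ge\delta(z)$, then $\delta(Z_T)\le Ks$ on $\{L_T^*\le s,\ Z_T\in D\}$.*

*(iii) $\delta(z')\le K(\delta(z)+\mathbf d(z,z'))$.*

*Proof.* On $\{L^*_T\le s\}$, for each member of $\mathscr R$ and $t\le T$,
$$|U_t-u|\le K_1s,\qquad|Y_t-y-tu|\le K_1st,$$
with $K_1\ge1$. For $\alpha>1$ this uses $t\le s^\alpha\le s$, and for $\alpha\le1$ there is no drift.

If $K_1s<\delta(z)$, the affine function $y+t(u-K_1s)$ is positive at $t=0$ and, by (3.1), at $t=(K_1s)^\alpha$. This proves (i).

Suppose now that $s\ge\delta(y,u)$, $y'\le y+Tu+K_1s^{1+\alpha}$ and $u'\le u+K_1s$. Let $S=2(K_1+1)s$. We have $y+s^\alpha u\le s^{1+\alpha}$, $u\le s$, and $0\le T+S^\alpha-s^\alpha\le S^\alpha$. Therefore
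$$y'+S^\alpha(u'-S)\le(1+K_1)s^{1+\alpha}+S^\alpha(s+K_1s-S)\le0.$$
So $\delta(y',u')\le S$, which gives (ii). Taking $T=0$ and $s=\delta(z)+\mathbf d(z,z')$ gives (iii); the case $s\ge1$ is trivial. ∎

*Proof of Theorem 1.2.* Normalize $\|f\|_\infty+\|F\|_\infty=1$. For each member of $\mathscr R$ we have $\tau\le\tau_Y$. Use (1.6) if $\alpha>1$, and Lemma 2.4 with $a_0=A=0$ otherwise. Together with Lemma 2.5 and (3.2), this gives, locally uniformly in $v$,
$$|\phi(t',z)|\le C\delta(z)^\gamma,\qquad t/2\le t'\le t.\tag{3.3}$$

Let $\ell=\mathbf d(z,z')$ and $\delta=\delta(z)$, and fix a small $c_0>0$. If $\ell\ge c_0\delta$, then (3.3) and Lemma 3.2(iii) prove the estimate.

Otherwise $\delta(z')\asymp\delta$ by Lemma 3.2(iii). Put $s=c_0\delta$. For small $c_0$, Lemma 3.2(i) applies to both $z$ and $z'$, and $s^\alpha\le t/2$. Set
$$T=(\ell s^\alpha)^{\alpha/(1+\alpha)}\le s^\alpha,\qquad g=1_D\,\phi(t-T,\cdot).$$
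For the process started from either point,
$$|g(Z_T)|\le C(\delta+L_T^*)^\gamma.$$
Indeed, this follows from Lemma 3.2(ii) and (3.3) when $\delta+L_T^*$ is small, and from the boundedness of $g$ otherwise.

Let $\bar g$ be $g$ truncated at $\pm C_1\delta^\gamma$, with $C_1$ so large that $\bar g(Z_T)=g(Z_T)$ on $\{L_T^*\le s\}$. On this event there is no killing. Since $\mathbb P(L_T^*>\lambda)\le CT\lambda^{-\alpha}$, the Markov property gives
$$|\phi(t,z)-P_T\bar g(z)|\le T+C\,\mathbb E[(\delta+L^*_T)^\gamma;\ L_T^*>s]\le CT\delta^{\gamma-\alpha},$$
and the same holds at $z'$. By Lemma 3.1,
$$|\phi(t,z)-\phi(t,z')|\le C\delta^\gamma\big(\ell T^{-1/\alpha}+T\delta^{-\alpha}\big)\le C\delta^\gamma(\ell/\delta)^{\alpha/(1+\alpha)}\le C\ell^\gamma,$$
because $\gamma<\alpha/(1+\alpha)$.

For optimality, let $\alpha>1$ and let $z_0$ be grazing. By (1.6), $P_t^\Omega1$ tends to zero at $z_0$, and it is comparable to $\mathbf d(z,z_0)^\gamma$ along $z=(x_0+\epsilon\nabla\rho(x_0),v_0)$. For $\alpha\le1$, take a convex domain whose boundary has a flat piece. There $a\equiv0$, so Lemmas 2.4 and 2.5 give the same behaviour. ∎

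## 4. Proof of Theorem 1.3

Throughout this section $\alpha>1$. Write $\mathbf h(z)=h(y,u)$ and $n_0=\nabla\rho(x_0)$, and define
$$Q_\ell=\{(t,x,v):\ 0\le t\le\ell^\alpha,\ x\in\Omega,\ |x-x_0-tv_0|\le\ell^{1+\alpha},\ |v-v_0|<\ell\}.$$
For small $\ell$, we have $\mathbf h\le C\ell^\gamma$ on $Q_\ell$.

Start the process from $z$ at time $t_1$, where $(t_1,z)\in Q_{\theta\ell}$ and $\theta$ is small. Let
$$\zeta=\tau\wedge\tfrac12\ell^\alpha\wedge\inf\{t\ge t_1:|V_t-v_0|\ge\ell\}.$$
Before $\zeta$, the process remains in $Q_\ell$.

**Lemma 4.1.** *There are $\theta,\ell_0,c_1,C>0$ such that the following hold for $\ell\le\ell_0$.*

*(i) For all $(t_1,z)\in Q_{\theta\ell}$,*
$$\mathbb E(\zeta-t_1)\le C\ell^{\alpha-\gamma}\mathbf h(z),\qquad\mathbb E\int_{t_1}^\zeta r(Y_t,U_t)^{\gamma-1}dt\le C\ell^{\alpha-1}\mathbf h(z).$$

*(ii) For every Borel set $E\subset\mathbb R^{2d}$, one of the sets $E'=E$ or $E'=E^c$ satisfies, for all $(t_1,z)\in Q_{\theta\ell}$,*
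$$\mathbb P\big(\zeta=\tfrac12\ell^\alpha,\ (\zeta,Z_\zeta)\in Q_\ell,\ Z_\zeta\in E',\ \mathbf h(Z_\zeta)\ge c_1\ell^\gamma\big)\ge c_1\ell^{-\gamma}\mathbf h(z).$$

*Proof.* Use the rescaled variables
$$\ell^{-\alpha}t,\quad\ell^{-1-\alpha}(x-x_0-tv_0),\quad\ell^{-1}(v-v_0),\quad\ell^{-1-\alpha}y,\quad\ell^{-1}u.$$
The law of the noise is unchanged. The drifts of $V$ and $U$ become $O(\ell^{\alpha-1})$, and $U=V\cdot n_0+O(\ell^{\alpha-1})$ before $\zeta$. Lemmas 2.1 and 2.4 therefore apply with constants independent of $\ell$.

Fix a small $\eta$ and put $\theta=\eta$. Measuring time from the start, in the new variables we have
$$\mathbb E(\tau\wedge\sigma_\eta)\asymp\ell^{-\gamma}\mathbf h(z),\qquad\mathbb P(\sigma_\eta<\tau)\le C\ell^{-\gamma}\mathbf h(z).$$
These bounds and (2.4) give (i) after scaling back.

For (ii), we stay in the new variables. Choose $T_1\in(1/4,1/2)$ so that, during $[T_1,1/2]$, the velocity changes by less than $1/8$ with probability at least $9/10$. Put $z_*=(T_1n_0/2,\ n_0/2)$.

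Lemma 3.1 is invariant under the rescaling. So there is a ball $O$ about $z_*$, of radius below $1/8$ and independent of $\ell$, with the following property. For the unkilled process started at time $T_1$ from any point of $O$, the probability of any set at time $1/2$ is within $1/10$ of its value for the starting point $z_*$. Choose $E'$ to have probability at least $1/2$ for the starting point $z_*$.

Now proceed in three stages.

1. As in (2.5), with probability at least $c\,\ell^{-\gamma}\mathbf h(z)$, the process is alive at $\sigma_\eta$ and its velocity jumps into $B(n_0/2,1/8)$. At that moment the time and the position are $O(\eta)$.

2. From each such state, a Lipschitz velocity path inside $B(n_0/2,3/16)$ leads to $z_*$ at time $T_1$. To construct it, move the velocity to $n_0/2$ in time $\eta$, and then correct the position by a bump of height $O(\eta)$. These paths form a relatively compact family. By the support property, for small $\ell$ the process reaches $O$ at time $T_1$, with its velocity staying in $B(n_0/2,1/4)$, with probability bounded below.

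3. From $O$, with probability at least $3/10$, the velocity stays in $B(n_0/2,1/4)$ and the process ends in $E'$.

In the last two stages $U\ge1/8$. Hence there is no killing, and the final value of $h$ is bounded below. ∎

*Proof of Theorem 1.3.* Denote the given time by $t_0$, normalize $\|f\|_\infty+\|F\|_\infty=1$, and put $\psi(t,z)=\phi(t_0-t,z)$. Decrease $\ell_0$ so that $\ell_0^\alpha\le t_0/2$. By (1.6) and Lemma 2.5, $|\psi|\le K\mathbf h$ on $Q_{\ell_0}$ for some $K$.

Let $\ell_k=\theta^k\ell_0$. We construct nested intervals $[\underline c_k,\overline c_k]\subset[-K,K]$ such that
$$\underline c_k\mathbf h\le\psi\le\overline c_k\mathbf h\ \text{ on }Q_{\ell_k},\qquad\omega_k:=\overline c_k-\underline c_k=2K\lambda^{(k-k_0)_+}.\tag{4.1}$$
The numbers $\lambda<1$ and $k_0$ are chosen below. For $k\le k_0$, take the interval $[-K,K]$.

Suppose that (4.1) holds up to $k\ge k_0$. Apply Lemma 4.1 with $\ell=\ell_k$ and
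$$E=\big\{z\in D:\ \psi(\tfrac12\ell_k^\alpha,z)\ge\tfrac12(\underline c_k+\overline c_k)\,\mathbf h(z)\big\}.$$
We treat the case $E'=E$; the other case is symmetric. Put $w=\psi-\underline c_k\mathbf h$, and let $(t_1,z)\in Q_{\ell_{k+1}}$.

Use the strong Markov property for $\psi$, Dynkin's formula for $\mathbf h$, and the bound $|\partial_uh|\le Cr^{\gamma-1}$. With Lemma 4.1(i), they give
$$\big|w(t_1,z)-\mathbb E[w(\zeta,Z_\zeta);\ \zeta<\tau]\big|\le C\ell_k^{\alpha-1}\mathbf h(z).\tag{4.2}$$
Dynkin's formula for a cutoff function at scale $s\in[\ell_k,1]$ also gives
$$\mathbb P(|V_\zeta-v_0|\ge s)\le Cs^{-\alpha}\,\mathbb E(\zeta-t_1)\le Cs^{-\alpha}\ell_k^{\alpha-\gamma}\mathbf h(z).\tag{4.3}$$

Split the expectation in (4.2) according to the size of $|V_\zeta-v_0|$.

- If it is less than $\ell_k$, then $w\ge0$. By Lemma 4.1(ii), the contribution is at least $\frac12c_1^2\omega_k\mathbf h(z)$.

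- If it lies in $[\ell_{k-i+1},\ell_{k-i})$ with $1\le i\le k$, the endpoint belongs to $Q_{\ell_{k-i}}$. There
$$w\ge-(\omega_{k-i}-\omega_k)\mathbf h\ge-C(\lambda^{-i}-1)\,\omega_k\ell_{k-i}^\gamma.$$
By (4.3), the contribution is at least $-C(\lambda^{-i}-1)\theta^{i(\alpha-\gamma)}\omega_k\mathbf h(z)$.

- If it is at least $\ell_0$, use $|w|\le C(1+|V_\zeta-v_0|)^\gamma$. The argument of Lemma 2.1 bounds the absolute value of the contribution by $C\,\mathbb E(\zeta-t_1)\le C\ell_k^{\alpha-1}\mathbf h(z)$.

Consequently, on $Q_{\ell_{k+1}}$,
$$\frac{w}{\omega_k\mathbf h}\ge\frac{c_1^2}2-C\sum_{i\ge1}(\lambda^{-i}-1)\theta^{i(\alpha-\gamma)}-C\,\frac{\ell_k^{\alpha-1}}{\omega_k}.$$
Choose $\lambda\in(\theta^{\alpha-1},1)$ so close to $1$ that the second term is at most $c_1^2/8$ in size and $1-\lambda\le c_1^2/4$. Then choose $k_0$ so large that the third term is at most $c_1^2/8$ in size for all $k\ge k_0$.

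We may now take $\underline c_{k+1}=\underline c_k+(1-\lambda)\omega_k$ and $\overline c_{k+1}=\overline c_k$, which proves (4.1). The theorem follows with $c(t_0,z_0)=\lim_k\underline c_k$ and $\varepsilon=\log\lambda/\log\theta$. ∎

## 5. Proof of Theorem 1.4

By Lemma 2.5, it suffices to estimate $m_\eta$ for one small $\eta$. If $z$ is close to $z_0$ and $\eta$ is small, then (1.4) holds and $a(Z_t)$ stays as close to $a_0$ as we wish before $\sigma_\eta$.

*Proof of (i).* Arrange that $|a(Z_t)-a_0|\le\epsilon$ before $\sigma_\eta$. Let $(Y^\pm,U^\pm)$ solve (1.4) with the same $\Lambda$ and initial point, but with the constant drifts $a_0\pm\epsilon$. Then $Y^-\le Y\le Y^+$ up to $\sigma_\eta$, so
$$\mathbb E(\tau_{Y^-}\wedge\sigma_\eta)\le m_\eta\le\mathbb E(\tau_{Y^+}\wedge\sigma_\eta).$$
Lemma 2.4 applies to both sides with $A=0$. Since $\gamma_*$ depends continuously on the drift, (i) follows.

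*Lower bounds in (ii) and (iii).* For $\alpha<1$, the process $S_t=\sum_{s\le t}|\Delta L_s|$ is a subordinator without drift. Hence $S_t/t\to0$ almost surely as $t\downarrow0$ [2, Chapter III, Proposition 8]. Also $|L_t|\le S_t$ and $|\Lambda_t|\le S_t$.

Arrange that $|a(Z_t)-a_0|\le|a_0|/4$ before $\sigma_\eta$. For a small $t_1$ independent of $z$, with probability at least $1/2$ we have $S_t\le|a_0|t/4$ for all $t\le t_1$. On this event, $\sigma_\eta\ge t_1$ and
$$Y_t\ge y+ut+\tfrac12\big(a_0-\tfrac12|a_0|\big)t^2,\qquad t\le t_1.$$
If $a_0<0$, the positive root of the right side is comparable to $u+\sqrt{u^2+y}$, which gives the lower bound in (ii). If $a_0>0$ and $u\ge0$, then $\tau\ge t_1$ on this event, so $m_\eta\ge t_1/2$.

*Upper bound in (ii).* Put $a'=|a_0|/2$ and
$$T(y,u)=\frac{u+\sqrt{u^2+2a'y}}{a'}.$$
Then $T\ge0$, $u\,\partial_yT-a'\partial_uT=-1$ and $0\le\partial_uT\le2/a'$. Before $\zeta=\tau\wedge\sigma_\eta$, we have $a(Z_t)\le-a'$, and all jumps of $\Lambda$ are smaller than $2\eta$. The change of variables formula for paths of finite variation gives
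$$\zeta\le T(y,u)+\frac2{a'}\sum_{s\le\zeta}|\Delta\Lambda_s|\,1_{\{|\Delta\Lambda_s|\le2\eta\}}.$$
Taking expectations yields $m_\eta\le T(y,u)+C\eta^{1-\alpha}m_\eta$. For small $\eta$, this proves (ii).

*End of the proof of (iii).* Let $z_1$ be a boundary point with $u<0$. For small $\eta$ depending on $z_1$, we have $\tau\wedge\sigma_\eta\le Cy$ near $z_1$. Thus $H\to0$ at $z_1$, for every $\alpha$. Such points accumulate at $z_0$, which proves (iii).

*Continuity.* Near an interior point, or a boundary point with $u>0$, the right side of (2.7) tends to zero uniformly. Hence $P_t^\Omega f$ extends continuously there. At boundary points with $u<0$, it tends to zero, as just shown. For $\alpha\ge1$, it also tends to zero at grazing points, by (1.6) and (i).

Finally, let $\alpha<1$ and $b=0$. If $\Omega$ is convex, Theorem 1.2 gives continuity. Otherwise, since $\Omega$ is smooth and connected, there are $x_0\in\partial\Omega$ and a tangent vector $v_0$ with $\nabla^2\rho(x_0)[v_0,v_0]>0$. By (iii) and Lemma 2.5, $P_t^\Omega1$ has no limit at $(x_0,v_0)$, for any $t>0$. ∎

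## References

[1] P. Auscher and L. Niebel, Existence and upper bounds of fundamental solutions to kinetic equations with rough non-local diffusion. arXiv:2610.06214.

[2] J. Bertoin, *Lévy Processes*. Cambridge Univ. Press, 1996.

[3] K. Bogdan, T. Grzywny and M. Ryznar, Heat kernel estimates for the fractional Laplacian with Dirichlet conditions. *Ann. Probab.* 38 (2010).

[4] Z.-Q. Chen, P. Kim and R. Song, Heat kernel estimates for the Dirichlet fractional Laplacian. *J. Eur. Math. Soc.* 12 (2010).

[5] Z. Hao, X. Peng and X. Zhang, Hörmander's hypoelliptic theorem for nonlocal operators. arXiv:1901.06621.

[6] H. Hou and X. Zhang, Heat kernel estimates for nonlocal kinetic operators. Preprint, 2024.

[7] H. J. Hwang, J. Jang and J. J. L. Velázquez, The Fokker–Planck equation with absorbing boundary conditions. *Arch. Ration. Mech. Anal.* 214 (2014).

[8] C. Imbert and L. Silvestre, The weak Harnack inequality for the Boltzmann equation without cut-off. *J. Eur. Math. Soc.* 22 (2020).

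[9] J.-F. Jabir and C. Profeta, A stable Langevin model with diffusive-reflective boundary conditions. *Stochastic Process. Appl.* 129 (2019).

[10] C. Kim, Formation and propagation of discontinuity for Boltzmann equation in non-convex domains. *Comm. Math. Phys.* 308 (2011).

[11] T. Lelièvre, M. Ramil and J. Reygner, A probabilistic study of the kinetic Fokker–Planck equation in cylindrical domains. *J. Evol. Equ.* 22 (2022).

[12] H. P. McKean, A winding problem for a resonator driven by a white noise. *J. Math. Kyoto Univ.* 2 (1963).

[13] Z. Ouyang and L. Silvestre, Conditional $L^\infty$ estimates for the non-cutoff Boltzmann equation in a bounded domain. *Arch. Ration. Mech. Anal.* 248 (2024).

[14] C. Profeta and T. Simon, Persistence of integrated stable processes. *Probab. Theory Related Fields* 162 (2015).

[15] X. Ros-Oton and J. Serra, The Dirichlet problem for the fractional Laplacian: regularity up to the boundary. *J. Math. Pures Appl.* 101 (2014).

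[16] X. Ros-Oton and M. Weidner, Optimal regularity for kinetic Fokker–Planck equations in domains. Preprint, 2025.

[17] L. Silvestre, Hölder estimates for kinetic Fokker–Planck equations up to the boundary. *Ars Inven. Anal.* (2022).

[18] X. Zhang, Densities for SDEs driven by degenerate α-stable processes. *Ann. Probab.* 42 (2014), 1885–1910.
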